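# Rigid approximately matricial C\*-algebras and hyperfinite II₁ factors in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a simple unital C\*-algebra $A$ of density $\aleph_1$, an inductive limit of full matrix algebras, such that every homomorphism $A\to\mathbb M_n(A)$ is equivalent to a multiple of the identity and every homomorphism $A^{\rm op}\to\mathbb M_n(A)$ is zero. Its tracial completion is a hyperfinite II₁ factor with the same properties. In particular, $A\otimes B$ does not embed into $A$ for any unital $B$ of dimension greater than one. In every regular uncountable density $\kappa$ there are $2^\kappa$ such algebras, pairwise non-embeddable. This answers the question of Farah and Hirshberg whether ZFC proves the existence of a simple nuclear C\*-algebra not isomorphic to its opposite.

## 1. Introduction

A unital C\*-algebra is *approximately matricial* (AM) if it is the closure of a directed union of unital full matrix subalgebras. Such an algebra is simple, has nuclear dimension zero, and has a unique tracial state. If it is infinite-dimensional, its weak closure in the trace representation is a hyperfinite II₁ factor.

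### Previous results

* Farah, Hathaway, Katsura and Tikuisis [FHKT] assumed the Continuum Hypothesis, or just $\mathfrak b=\mathfrak c$. They constructed a simple C\*-algebra of nuclear dimension zero that is not $\mathcal Z$-stable, and a hyperfinite II₁ factor that is not $\mathcal R$-stable.
* Suzuki [Su] removed the set-theoretic hypothesis. He obtained simple AF algebras and hyperfinite II₁ factors without nontrivial central sequences. He also obtained ones that are tensorially prime and have no infinite-dimensional regular abelian subalgebra.
* Stronger rigidity is known under Jensen's $\diamondsuit_{\aleph_1}$. With this axiom, Farah and Hirshberg [FH1] constructed an AM algebra that has only inner automorphisms and is not isomorphic to its opposite. They asked whether a simple nuclear C\*-algebra not isomorphic to its opposite can be constructed in ZFC. In [FH2], again with $\diamondsuit_{\aleph_1}$, they constructed a hyperfinite II₁ factor that has only inner automorphisms, has trivial fundamental group, and is not isomorphic to its opposite.
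* Farah and Katsura [FK] constructed $2^\kappa$ nonisomorphic AM algebras and hyperfinite II₁ factors in each uncountable density $\kappa$.

Rigidity of all embeddings is known for certain non-amenable factors; see Popa–Vaes [PV]. Simple C\*-algebras that do not embed into their opposites were recently obtained in [FIT], also by way of non-amenable factors.

### The new result

Homomorphisms are \*-homomorphisms and need not be unital. Between von Neumann algebras they are normal.

**Theorem A (ZFC).** *Let $\kappa$ be a regular uncountable cardinal, for example $\aleph_1$. There are $2^\kappa$ unital AM algebras $A_i$ of density $\kappa$, each an inductive limit of algebras $\mathbb M_{2^m}(\mathbb C)$, with the following properties. Let $M_i$ be the hyperfinite II₁ factor generated by $A_i$. Then (a)–(d) hold both for $(X_i)=(A_i)$ and for $(X_i)=(M_i)$, for all $n\ge1$.*

*(a) Every nonzero homomorphism $X_i\to\mathbb M_n(X_i)$ has the form $a\mapsto v(1_k\otimes a)v^*$, where $1\le k\le n$, $v\in\mathbb M_{n,k}(X_i)$ and $v^*v=1_k$.*

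*(b) Every homomorphism $X_i^{\rm op}\to\mathbb M_n(X_j)$ is zero, for all $i,j$.*

*(c) Every homomorphism $X_i\to\mathbb M_n(X_j)$ is zero if $i\ne j$.*

*(d) $X_i$ has no nontrivial central sequences, is not a tensor product of two infinite-dimensional algebras, and has no infinite-dimensional regular abelian \*-subalgebra.*

**Corollary B.** *Let $X$ be any of these algebras.*

1. *Every nonzero endomorphism of $X$ is an inner automorphism, and $X\not\cong X^{\rm op}$.*
2. *If $B$ is unital and $X\otimes B$ embeds into $\mathbb M_n(X)$, then $B$ embeds into $\mathbb M_n(\mathbb C)$.*
3. *$M_i$ embeds unitally into its amplification $M_i^t$ only when $t$ is an integer. Hence its fundamental group is trivial.*

Indeed, isometries in $X$ are unitaries, and the relative commutant of $1_k\otimes X$ in $\mathbb M_k(X)$ is $\mathbb M_k(\mathbb C)$.

Part 2, with $B=\mathcal Z$ or $\mathcal R$, contains the main theorems of [FHKT]. Parts 1 and 3 remove $\diamondsuit_{\aleph_1}$ from the results of [FH1, FH2] quoted above and answer the question from [FH1]. To my knowledge, (a) and (b) are new for infinite-dimensional simple nuclear C\*-algebras and for hyperfinite II₁ factors even under additional axioms. Part (d) shows that the same algebras also have Suzuki's properties.

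### Method and credits

The algebras are twisted group algebras of a locally finite 2-group $G$. Following Suzuki, $G$ is a wreath product iterated along an ordinal.

We attach stationary sets to certain abelian subgroups, called *marks*. This is in the spirit of Shelah's ladder-system constructions and of [FK]. Every homomorphism must then respect each mark at the level of Fourier supports (§4).

The marks form rigid systems of subspaces, an idea going back to Brenner [Br]. Section 2 proves an analytic form of this rigidity. Its key step resembles the linearity test of [BLR] and the height arguments of [IPV]. A weak mixing argument (§5) passes from the marks to all of $G$, and we finish by pressing down, as in [FH2].

### Conventions

Let $\mu$ be a normalised $\mathbb T$-valued 2-cocycle on a group $G$. The regular $\mu$-representation $(u_g)$ generates $C^*(G,\mu)\subset L(G,\mu)$, with canonical trace $\tau$. The opposite algebras are isomorphic to those given by $\bar\mu$. For a subgroup $K$, we write $L(K)$ for the corresponding von Neumann subalgebra.

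For a matrix $\eta$ with entries in $\ell^2(G)$, let $\hat\eta(g)$ denote its Fourier coefficients, and let $\|\eta\|_2^2$ be the sum of the squared norms of its entries. Its *support* $\{g:\hat\eta(g)\neq0\}$ is countable. A *polynomial* is a matrix with finite support. By Kaplansky's theorem, every matrix over $L(G,\mu)$ is a $\|\cdot\|_2$-limit of polynomials of no larger operator norm.

For $X\subset G$, let $E_X$ be the orthogonal projection onto the matrices supported in $X$. If $X$ is a subgroup, this is the entrywise conditional expectation, and it maps $C^*(G,\mu)$ into itself.

From set theory we use the basic facts on clubs, Fodor's lemma, and Solovay's theorem that every stationary subset of $\kappa$ splits into $\kappa$ stationary sets [J, Chapter 8].

## 2. A rigid system of subspaces

Let $\lambda$ be an infinite cardinal. Let $Y$ be the $\mathbb F_2$-vector space with basis $y_{i,m}$ ($i<\lambda$, $m\ge0$), and put $Y_i=\operatorname{span}_m y_{i,m}$. Define linear maps by $T_0=\mathrm{id}$ and

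$$T_1y_{i,m}=\begin{cases}y_{i,m-1}&m\ge1,\\0&m=0,\end{cases}\qquad T_2y_{i,m}=\begin{cases}y_{i,m}&m\text{ is a square},\\0&\text{otherwise.}\end{cases}$$

Put $V=Y\oplus Y$. Let $\mathcal K$ consist of the five *main* subspaces

$$Y\oplus0,\qquad0\oplus Y,\qquad\operatorname{graph}(T_j)\quad(j=0,1,2),$$

together with all the subspaces $Y_i\oplus0$.

Let $W\subset V$ be the graph of the forward shift $y_{i,m}\mapsto y_{i,m+1}$. The shift raises the largest index $m$ occurring in a nonzero vector, and no $T_j$ does. Hence

$$W\cap K=0\quad(K\in\mathcal K),\qquad\dim W=\dim V/W=\lambda.\tag{1}$$

Let $D=L(V)$ be the untwisted group von Neumann algebra, which is abelian.

**Proposition 2.1.** *Let $\psi:D\to D$ be a nonzero normal homomorphism. Suppose that for each $K\in\mathcal K$ and $\rho>0$ there is a finite subgroup $F\le V$ such that*

$$\|\psi(u_x)-E_{K+F}\psi(u_x)\|_2\le\rho\qquad(x\in K).\tag{2}$$

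*Then there is a nonzero projection $c\in D$ with $|\tau(c\,\psi(u_x)u_x)|\ge\tau(c)/2$ for all $x\in V$.*

*Proof.* Put $q=\psi(1)$ and $\varepsilon=10^{-3}$. Choose $\rho>0$ with $11\rho<\varepsilon\tau(q)$.

**Step 1: localisation.** Choose a finite subspace $Z=\operatorname{span}\{y_{i,m}:i\in J,\ m<m_0\}$ so large that $F=Z\oplus Z$ satisfies (2) for the five main subspaces, and $\|q-E_Fq\|_2\le\rho$. Each $T_j$ maps $Z$ into $Z$.

For a minimal projection $c\in L(F)$, put $\|a\|_c^2=\tau(c|a|^2)/\tau(c)$. For a main subspace $K$ and $x\in K$, put

$$d_{c,K}(x)=\|\psi(u_x)-E_{K+F}\psi(u_x)\|_c.$$

Since $c\in L(K+F)$, this is the $\|\cdot\|_c$-distance from $\psi(u_x)$ to $L(K+F)$. Multiplying the contractive approximants gives $d_{c,K}(x)\le d_{c,K}(x')+d_{c,K}(x+x')$.

Average over $x'$ with an invariant mean $\mathfrak m$ on $K$. This gives $\sup d_{c,K}\le2\mathfrak m(d_{c,K})$. By Cauchy–Schwarz and (2), $\sum_c\tau(c)d_{c,K}(x)\le\rho$ for every $x\in K$. Therefore

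$$\sum_c\tau(c)\sup d_{c,K}\le2\rho.$$

With $q_c=\tau(qc)/\tau(c)$, we also have

$$\sum_c\tau(qc)\|1-q\|_c=\sum_c\tau(c)q_c(1-q_c)^{1/2}\le\Big(\sum_c\tau(c)q_c(1-q_c)\Big)^{1/2}=\|q-E_Fq\|_2\le\rho.$$

Hence $\sum_c\tau(qc)\big(\|1-q\|_c+\sum_K\sup d_{c,K}\big)\le11\rho<\varepsilon\tau(q)$. So we can fix $c$ such that $\|1-q\|_c<\varepsilon$ and $\sup d_{c,K}<\varepsilon$ for all five main $K$.

Let $Y'$ be the span of the basis vectors outside $Z$, and let $V'=Y'\oplus Y'$. A bar denotes the coordinate projection onto $Y'$ or $V'$. We have $D=L(F)\otimes L(V')$, so we can define $\omega_x\in L(V')=L(Y')\bar\otimes L(Y')$ by $c\,\omega_x=c\,\psi(u_x)$.

The $\omega_x$ are self-adjoint contractions. They satisfy $\omega_x\omega_{x'}=\omega_{x+x'}$ and $\|\omega_x\|_2>1-\varepsilon$. Moreover $\|\omega_x-E_{\bar K}\omega_x\|_2<\varepsilon$ whenever $K$ is main and $x\in K$.

**Step 2: linearity.** Define contractions $a_y,b_y\in L(Y')$ by

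$$a_y\otimes1=E_{Y'\oplus0}\,\omega_{(y,0)},\qquad1\otimes b_y=E_{0\oplus Y'}\,\omega_{(0,y)}.$$

Then $\|\omega_{(y,y')}-a_y\otimes b_{y'}\|_2<2\varepsilon$.

Let $T\in\{T_0,T_1,T_2\}$ and $K=\operatorname{graph}(T)$. Since $TZ\subset Z$, we have $\bar K=\{(v,\overline{Tv}):v\in Y'\}$. The estimates above give $\|E_{\bar K}(a_y\otimes b_{Ty})\|_2>1-4\varepsilon$, so

$$\sum_{v\in Y'}|\hat a_y(v)|^2\,|\hat b_{Ty}(\overline{Tv})|^2>1-8\varepsilon.\tag{3}$$

Take $T=T_0$. Since $\sum_v|\hat b_y(v)|^2\le1$, there is a unique $\varphi(y)\in Y'$ with $|\hat a_y(\varphi(y))|^2>1-8\varepsilon$. For each $T$, the terms of (3) with $v\ne\varphi(y)$ then sum to less than $8\varepsilon$. Thus

$$|\hat b_{Ty}(\overline{T\varphi(y)})|^2>1-16\varepsilon.$$

In particular $|\hat b_y(\varphi(y))|^2>1-16\varepsilon$ for every $y$. A contraction has at most one coefficient this large, so

$$\varphi(T_jy)=\overline{T_j\varphi(y)}\qquad(j=1,2).\tag{4}$$

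Put $\Phi(y,y')=(\varphi(y),\varphi(y'))$. For every $x\in V$ we obtain

$$|\tau(c\,\psi(u_x)u_{\Phi(x)})|/\tau(c)=|\hat\omega_x(\Phi(x))|>1-18\varepsilon>1/2.\tag{5}$$

So $\omega_x$ is within $\sqrt{36\varepsilon}<1/5$ of $\pm u_{\Phi(x)}$ in $\|\cdot\|_2$. By multiplicativity, $u_{\Phi(x+x')}$ is within $3/5$ of $\pm u_{\Phi(x)+\Phi(x')}$. Hence $\Phi$ and $\varphi$ are linear.

**Step 3: identification of $\varphi$.** We draw two consequences from (5).

(i) *$\varphi(Y_i)$ lies in the sum of $Y_i$ and a finite subspace.* Since $c=|F|^{-1}\sum_{f\in F}\pm u_f$, the element $\psi(u_x)$ has a coefficient of modulus at least $\tau(c)/2$ at some point of $\Phi(x)+F$. Now apply (2) to $Y_i\oplus0$ with tolerance $\tau(c)/4$.

(ii) *For each $i$, $\varphi(y_{i,m})\ne0$ for all large $m$.* Indeed, normality of $\psi$ gives $\tau(c\,\psi(u_{(y_{i,m},0)}))\to0$ as $m\to\infty$.

For $y_{j,l}\in Y'$, let $[i,m;j,l]$ be the coefficient of $y_{j,l}$ in $\varphi(y_{i,m})$. Relation (4) for $T_1$ gives

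$$[i,m;j,l]=[i,m+k;j,l+k]\qquad(k\ge0).$$

Suppose this coefficient is $1$. By (4) for $T_2$, the number $m+k$ is a square exactly when $l+k$ is, for all $k\ge0$. This forces $m=l$. By (i), we also have $i=j$.

By (ii) and the shift relation, $[i,m;i,m]=1$ whenever $y_{i,m}\in Y'$. Thus $\Phi(x)=\bar x$. Since $cu_{\bar x}=\pm cu_x$, the conclusion follows from (5). ∎

## 3. The construction

Call a pair $(\Gamma,\mu)$ *admissible* if $\Gamma$ is perfect and every finite subset of $\Gamma$ lies in a finite 2-subgroup $\Gamma_0$ such that $\operatorname{span}\{u_g:g\in\Gamma_0\}$ is a full matrix algebra. Then $C^*(\Gamma,\mu)$ is an inductive limit of algebras $\mathbb M_{2^m}(\mathbb C)$. Admissibility passes to increasing unions.

The first lemma combines McLain's group [Mc] with the construction of nondegenerate cocycles from simply transitive affine actions (compare [EG]).

**Lemma 3.1.** *There is a countably infinite admissible pair $(P,\nu)$ containing*

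* *an involution $t$ with $u_t^2=1$, and*
* *commuting elements $a_0,b_0$ with $u_{a_0}u_{b_0}=\pm\sqrt{-1}\,u_{b_0}u_{a_0}$.*

*Proof.* Let $\Omega$ be the compact space of all upper unitriangular $\mathbb Q\times\mathbb Q$ matrices over $\mathbb Z/4$. Let $U\subset\Omega$ be the group of those with finitely many nonzero off-diagonal entries. It acts on $\Omega$ by left multiplication:

$$(gx)_{jl}=x_{jl}+\sum_{j<k<l}g_{jk}x_{kl}+g_{jl}\qquad(j<l).$$

Let $\Lambda\cong\bigoplus_{j<l}\mathbb Z/4$ be the group of functions on $\Omega$ generated by $\chi_{jl}(x)=(\sqrt{-1})^{x_{jl}}$. The formula shows that $U$ permutes $\Lambda$ up to scalars. This defines an action of $U$ on $\Lambda$ by automorphisms. Put $P=\Lambda\rtimes U$.

In $C(\Omega)\rtimes U$, with canonical unitaries $v_g$, the unitaries $\chi v_g$ ($\chi\in\Lambda$, $g\in U$) are linearly independent. They multiply as in $P$ up to scalars, and these scalars define $\nu$.

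For finite $L\subset\mathbb Q$, restricting to indices in $L$ gives a finite 2-subgroup $\Lambda_L\rtimes U_L$. Its twisted group algebra is the crossed product $C(U_L)\rtimes U_L$ by left translation, which is a full matrix algebra. These subgroups exhaust $P$.

The elementary matrices $\sigma_{jl}$ generate $U$. For $j<k<l$ we have

$$\sigma_{jl}=[\sigma_{jk},\sigma_{kl}],\qquad\chi_{jl}(\sigma_{jk}x)=\chi_{jl}(x)\chi_{kl}(x).$$

Since $\mathbb Q$ is dense and has no least element, every $\sigma_{jl}$ and every $\chi_{kl}$ is a commutator. So $P$ is perfect.

Finally, $\chi_{01}(\sigma_{01}x)=\sqrt{-1}\,\chi_{01}(x)$. Take $a_0=\chi_{01}$, $b_0=\sigma_{01}$ and $t=\chi_{01}^2$. ∎

Given $(\Gamma,\mu)$ and a $\Gamma$-set $I$, let $P^{(I)}$ be the group of finitely supported functions $I\to P$. Extend $\mu$ to $P^{(I)}\rtimes\Gamma$ by

$$\mu(bg,b'g')=\mu(g,g')\prod_{i\in I}\nu\big(b_i,(g\cdot b')_i\big).$$

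This is a cocycle, because the product cocycle on $P^{(I)}$ is $\Gamma$-invariant. For both $\mu$ and $\bar\mu$ we have

$$u_gu_bu_g^*=u_{g\cdot b}\qquad(g\in\Gamma,\ b\in P^{(I)}).\tag{6}$$

Write $t[i]$ for the function with value $t$ at $i$ and $1$ elsewhere. The $t[i]$ form a basis of an $\mathbb F_2$-vector space on which $\mu$ is identically $1$.

**Lemma 3.2.** *If $(\Gamma,\mu)$ is admissible, so is $(P^{(I)}\rtimes\Gamma,\mu)$.*

*Proof.* The group is generated by perfect subgroups, so it is perfect.

Each finite subset lies in a subgroup $P_0^{I_0}\rtimes\Gamma_0$, where $P_0$ and $\Gamma_0$ are as in the definition of admissibility and $I_0$ is finite and $\Gamma_0$-invariant. The twisted algebra of $P_0^{I_0}$ is a tensor power of a full matrix algebra. The action of $\Gamma_0$ on it is implemented by the representation $g\mapsto w_g$ by permutation unitaries in that tensor power.

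The unitaries $w_g^*u_g$ commute with the tensor power and multiply with cocycle $\mu$. So they span a full matrix algebra. These two commuting matrix algebras generate the twisted algebra of $P_0^{I_0}\rtimes\Gamma_0$, which is therefore a full matrix algebra. ∎

### The recursion

Fix a stationary set $S\subset\{\delta<\kappa:\operatorname{cf}\delta=\omega\}$. Partition it into stationary sets $S_{\beta,\iota}$ ($\beta,\iota<\kappa$). By moving exceptional points into $S_{0,0}$, we may assume that every element of $S_{\beta,\iota}$ exceeds $\beta$.

We define a chain of admissible pairs $(G_\alpha,\mu)$. Start with $(G_0,\mu)=(P,\nu)$, take unions at limits, and put

$$G_{\alpha+1}=B_\alpha\rtimes G_\alpha,\qquad B_\alpha=P^{(I_\alpha)}.$$

The data at stage $\alpha$ are defined in the following order.

1. **The subgroup $H_\alpha\le G_\alpha$.** If $\alpha\notin S$, put $H_\alpha=1$. If $\alpha\in S_{\beta,\iota}$, choose $\beta<\gamma_0<\gamma_1<\cdots$ with supremum $\alpha$. Using the data from steps 2 and 3 at earlier stages, put
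$$H_\alpha=\langle K_{\beta,\iota},\ s_{\beta,\gamma_0},\ s_{\beta,\gamma_1},\dots\rangle.$$

2. **The $G_\alpha$-set $I_\alpha$.** With $\lambda_\alpha=|G_\alpha|$, put
$$I_\alpha=(G_\alpha\times\lambda_\alpha)\ \sqcup\ \bigsqcup_{\beta<\alpha}G_\alpha/V_\beta\ \sqcup\ G_\alpha/H_\alpha,$$
with the left translation action. Name the following elements of $B_\alpha$:
$$e^\alpha_g=t[(g,0)]\quad(g\in G_\alpha),\qquad s_{\beta,\alpha}=t[V_\beta],\qquad z_\alpha=t[H_\alpha].$$

3. **The marks.** Let $W_\alpha$ be spanned by all the $e^\alpha_g$. Let $V_\alpha$ be spanned by $W_\alpha$ and the elements $t[(1,j)]$ with $0<j<\lambda_\alpha$. By (1), we can identify the pair $(V_\alpha,W_\alpha)$ with the pair $(V,W)$ of §2 for $\lambda=\lambda_\alpha$. Let $\mathcal K_\alpha$ correspond to $\mathcal K$. Enumerate $\mathcal K_\alpha\cup\{V_\alpha\}$, with repetitions, as $(K_{\alpha,\iota})_{\iota<\kappa}$. These subgroups are the *marks*.

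By regularity of $\kappa$, we have $|G_\alpha|<\kappa$ for all $\alpha<\kappa$. Put

$$G=\bigcup_{\alpha<\kappa}G_\alpha,\qquad A=C^*(G,\mu),\qquad M=L(G,\mu).$$

Then $A$ is AM of density $\kappa$, and $M$ is the hyperfinite II₁ factor it generates. Write $E_\alpha=E_{G_\alpha}$.

We record four facts.

* The element $s_{\beta,\alpha}$ commutes with $V_\beta$. By (6), $u_{z_\alpha}$ commutes with $L(H_\alpha)$.
* For $1\ne g\in G_\alpha$, we have $V_\alpha\cap g\cdot V_\alpha=W_\alpha=g\cdot W_\alpha$.
* There is a homomorphic retraction $r_\beta:G\to G_\beta$ that kills every $B_\alpha$ with $\alpha\ge\beta$.
* For $g\in G_\alpha$, the element $e^\alpha_1ge^\alpha_1$ lies in $G_\alpha$ only if $g=1$. So the self-adjoint unitary $\ell_\alpha=u_{e^\alpha_1}$ satisfies

$$E_\alpha(\ell_\alpha a\ell_\alpha)=\tau(a)1\qquad(a\in L(G_\alpha)).\tag{7}$$

**Lemma 3.3.** *Let $F\subset G$ be finite.*

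*(i) If $\delta\in S_{\alpha,\iota}$ and $\alpha<\beta<\delta$, then $G_\beta\cap FH_\delta F\subset F'K_{\alpha,\iota}F'$ for some finite $F'$.*

*(ii) If $\delta$ is a limit ordinal and $F\cap G_\delta=\emptyset$, then*
$$G_\delta\cap FG_\delta F^{-1}\subset G_\beta\cup F'H_\delta F'$$
*for some $\beta<\delta$ and some finite $F'$. If $\delta\notin S$, one can take $F'=\emptyset$.*

*(iii) If $K\in\mathcal K_\alpha$, then $V_\alpha\cap FKF\subset K+F'$ for some finite subgroup $F'\le V_\alpha$.*

*Proof.* (i) The intersection lies in $r_\beta(F)r_\beta(H_\delta)r_\beta(F)$. The group $r_\beta(H_\delta)$ is generated by $K_{\alpha,\iota}$ and finitely many elements commuting with it. Those elements generate a finite group.

(ii) Let $f,f'\in F$. If $G_\delta\cap fG_\delta f'^{-1}$ is nonempty, it is a coset of $\Gamma=G_\delta\cap fG_\delta f^{-1}$.

Write $f=bg$ with $1\ne b\in B_\alpha$, $g\in G_\alpha$ and $\alpha\ge\delta$. For $h\in\Gamma$ we have $b^{-1}hb\in G_\alpha$, which means $h\cdot b=b$. So $\Gamma$ permutes the finite nonempty support of $b$. A finite-index subgroup of $\Gamma$ therefore fixes a point of $I_\alpha$.

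The stabiliser of that point in $G_\alpha$ is conjugate to a group $Q$ which is $1$, some $V_\gamma$, or $H_\alpha$. Applying $r_\delta$, we see that $\Gamma$ is covered by finitely many sets $a\,r_\delta(Q)\,a'$ with $a,a'\in G_\delta$.

The group $r_\delta(V_\gamma)$ is trivial if $\gamma\ge\delta$, and lies in $G_{\gamma+1}$ if $\gamma<\delta$. If $\alpha>\delta$ and $\alpha\in S$, only finitely many terms of the sequence $(\gamma_m)$ chosen at $\alpha$ lie below $\delta$. Then $r_\delta(H_\alpha)$ is generated by a subgroup of some $r_\delta(V_\gamma)$ and finitely many further elements. Thus $r_\delta(Q)$ lies in some $G_\beta$ with $\beta<\delta$, unless $\alpha=\delta\in S$ and $Q=H_\delta$. This proves (ii).

(iii) Fix $f,f'\in F$, and consider solutions of $v=fxf'$ with $v\in V_\alpha$ and $x\in K$. Applying $r_{\alpha+1}$, we may assume $f=bg$ and $f'=g'b'$, with $b,b'\in B_\alpha$ and $g,g'\in G_\alpha$. If a solution exists, then $gg'=1$ and $v=b(g\cdot x)b'$.

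The vector $d=v+g\cdot x$ is therefore supported in $\operatorname{supp}b\cup\operatorname{supp}b'$, so it takes only finitely many values. If $g=1$, then $v=x+d$ with $d\in V_\alpha$. If $g\ne1$, two solutions with the same $d$ satisfy

$$v+v'=g\cdot(x+x')\in V_\alpha\cap g\cdot K=g\cdot(W_\alpha\cap K)=0$$

by (1). So in this case there are only finitely many $v$. ∎

**Lemma 3.4.** *Let $R\subset\kappa$ be a stationary set of limit ordinals, and let $\eta_\delta\in\ell^2(G_\delta)^n$ for $\delta\in R$. For every $\varepsilon>0$ there is a stationary $R'\subset R$ with $\|\eta_\gamma-\eta_\delta\|_2<\varepsilon$ for all $\gamma,\delta\in R'$.*

*Proof.* Approximate $\eta_\delta$ within less than $\varepsilon/2$ by a polynomial with coefficients in $\mathbb Q(\sqrt{-1})$, supported in some $G_{\beta(\delta)}$ with $\beta(\delta)<\delta$. By Fodor's lemma, $\beta(\delta)$ is constant on a stationary set. Fewer than $\kappa$ polynomials then occur, so one of them occurs stationarily often. ∎

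## 4. Homomorphisms respect the marks

Let $(G,\mu)$ and $(G',\mu')$ be constructed from stationary sets $S$ and $S'$. Let $\mu_0\in\{\mu,\bar\mu\}$, and let

$$\theta:L(G,\mu_0)\to\mathbb M_n(L(G',\mu'))$$

be a nonzero homomorphism. Put $p=\theta(1)$. The domain is a II₁ factor, so $\theta$ is injective and scales the trace.

**Lemma 4.1.** *There is a club $C\subset\kappa$ of limit ordinals with the following property. For $\delta\in C$, the map $\theta$ sends elements supported in $G_\delta$ to matrices supported in $G'_\delta$, and elements supported outside $G_\delta$ to matrices supported outside $G'_\delta$.*

*Proof.* Each $\theta(u_g)$ has countable support. These matrices are pairwise orthogonal and have equal norms. By Bessel's inequality, each $h\in G'$ lies in only countably many of their supports.

So for each $\alpha<\kappa$ there is $f(\alpha)<\kappa$ such that:

* $\operatorname{supp}\theta(u_g)\subset G'_{f(\alpha)}$ for all $g\in G_\alpha$;
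* $g\in G_{f(\alpha)}$ whenever $\operatorname{supp}\theta(u_g)$ meets $G'_\alpha$.

Let $C$ consist of the limit ordinals closed under $f$. The assertion holds for the $u_g$, and hence in general by $\|\cdot\|_2$-continuity. ∎

**Proposition 4.2.** *(i) The set $S\setminus S'$ is not stationary.*

*(ii) Suppose the two constructions coincide. For every mark $K$ and every $\varepsilon>0$ there is a finite $F\subset G$ such that*

$$\|\theta(a)-E_{FKF}\theta(a)\|_2\le4\varepsilon\qquad(a\in L(K),\ \|a\|\le1).$$

*Proof.* Let $\varepsilon>0$, and let $\delta\in S_{\alpha,\iota}$ be a limit point of $C$. Put $K=K_{\alpha,\iota}$ and $z=\theta(u_{z_\delta})$. Then $zz^*=p$, and $z$ commutes with $\theta(L(H_\delta))$. By Lemma 4.1, $z$ is supported outside $G'_\delta$.

Choose a polynomial $z_0$, with support $F_0$ disjoint from $G'_\delta$, such that $\|z_0\|\le2$ and $\|z-z_0\|_2\le\varepsilon$. To obtain it, take a contractive polynomial approximant and subtract its image under $E_{G'_\delta}$.

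For every contraction $b\in L(H_\delta)$, the matrix $\theta(b)=z\theta(b)z^*$ is supported in $G'_\delta$. Hence

$$\|\theta(b)-E_{G'_\delta}(z_0\theta(b)z_0^*)\|_2\le3\varepsilon.$$

The approximant is supported in $G'_\delta\cap F_0G'_\delta F_0^{-1}$. By Lemma 3.3(ii), this set lies in $G'_\beta\cup F_1H'_\delta F_1$ for some $\beta<\delta$ and finite $F_1$, both independent of $b$. Increase $\beta$ so that $\beta\in C$ and $\alpha<\beta<\delta$.

Fix a generator $s=s_{\alpha,\gamma_m}$ of $H_\delta$ with $\gamma_m\ge\beta$. If $a\in L(K)$ is a contraction, then $au_s\in L(H_\delta)$ is supported outside $G_\beta$. So $\theta(au_s)$ is supported outside $G'_\beta$, and therefore

$$\|\theta(au_s)-E_{F_1H'_\delta F_1}\theta(au_s)\|_2\le3\varepsilon.\tag{8}$$

(i) If $S\setminus S'$ were stationary, we could choose $\delta\notin S'$ and take $F_1=\emptyset$. Then (8) with $a=1$ gives $\|p\|_2\le3\varepsilon$. This is false for small $\varepsilon$.

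(ii) Given a mark $K=K_{\alpha,\iota}$, a suitable $\delta$ exists because $S_{\alpha,\iota}$ is stationary. Choose a contractive polynomial $y$ with $\|y-\theta(u_s)^*\|_2\le\varepsilon$. By (8), $\theta(a)=\theta(au_s)\theta(u_s)^*$ is within $4\varepsilon$ of

$$\big(E_{F_1H_\delta F_1}\theta(au_s)\big)\,y.$$

This matrix is supported in $F_2H_\delta F_2$ for a finite $F_2$ independent of $a$. Since $\theta(a)$ is supported in $G_\beta$, we finish by applying $E_\beta$ and Lemma 3.3(i). ∎

## 5. Classification of homomorphisms

Until the end of Proposition 5.3, let $\theta:L(G,\mu_0)\to\mathbb M_n(M)$ be a nonzero homomorphism, with $p$ and $C$ as in §4.

We use Popa's intertwining theorem [Po, Theorem 2.1 and Corollary 2.3] in the following special case. No separability is required; see [HI, §4].

> Let $N$ be a von Neumann algebra with a faithful normal tracial state. Let $Q\subset pNp$ and $D\subset N$ be unital abelian von Neumann subalgebras. Suppose there is no net of unitaries $w_k\in Q$ with $\|E_D(aw_kb)\|_2\to0$ for all $a,b\in N$. Then there are a normal homomorphism $\psi:Q\to D$ and a nonzero partial isometry $v\in pN$ such that $wv=v\psi(w)$ for all $w\in Q$.

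**Lemma 5.1.** *For every $\alpha<\kappa$ there are columns $\xi,\zeta\in\mathbb M_{n,1}(M)$ such that*

$$\inf_{x\in V_\alpha}|\tau(\zeta^*\theta(u_x)\xi u_x)|>0.$$

*Proof.* Put $V=V_\alpha$ and $D=L(V)$. Both $\mu$ and $\mu_0$ equal $1$ on $V\times V$.

Apply Popa's theorem to $\theta(D)$ and $1_n\otimes D$ inside $\mathbb M_n(M)$. A net as in its statement would satisfy $\|E_{FVF}w_k\|_2\to0$ for every finite $F\subset G$. Proposition 4.2(ii) for the mark $V$ excludes this. Taking a nonzero column of $v$, we get $0\ne\xi=p\xi$ and a normal homomorphism $\psi:D\to D$ with $\theta(a)\xi=\xi\psi(a)$ for $a\in D$.

Let $h=E_V(\xi^*\xi)$, a nonzero positive element of $\psi(1)D$. Choose $r>0$ with $q=1_{[r,\infty)}(h)\ne0$. Replace $\xi$ by $\xi qh^{-1/2}$ and $\psi$ by $q\psi$. Then $E_V(\xi^*\xi)=\psi(1)=q$, and so

$$\psi(a)=E_V(\xi^*\theta(a)\xi)\qquad(a\in D).$$

Let $K\in\mathcal K_\alpha$ and $\rho>0$. Approximate $\xi$ by a polynomial of norm at most $\|\xi\|$, and apply Proposition 4.2(ii) to $K$. We obtain a finite $F\subset G$ such that every $\psi(u_x)$ with $x\in K$ is within $\rho$ of a vector supported in $V\cap FKF$. By Lemma 3.3(iii), $\psi$ satisfies (2).

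Proposition 2.1 now provides a projection $c$, and $\zeta=\xi c$ has the required property. ∎

On $\mathcal H=p\,\ell^2(G)^n$, define unitaries

$$\pi(g)\eta=\theta(u_g)\,\eta\,u_g^*.$$

They form a projective representation of $G$ with cocycle $\mu_0\bar\mu$. For $\delta\in C$, the subspace $\mathcal H_\delta=p\,\ell^2(G_\delta)^n$ is nonzero, lies in $\ell^2(G_\delta)^n$, and is $\pi(G_\delta)$-invariant.

**Lemma 5.2.** *For $\delta\in C$, the space $\mathcal H_\delta$ has a nonzero finite-dimensional $\pi(G_\delta)$-invariant subspace.*

*Proof.* Suppose not. Then no nonzero Hilbert–Schmidt operator on $\mathcal H_\delta$ commutes with $\pi(G_\delta)$. So for any $\eta_1,\dots,\eta_m\in\mathcal H_\delta$, the closed convex hull of the $(\pi\otimes\bar\pi)(G_\delta)$-orbit of $\sum_j\eta_j\otimes\bar\eta_j$ contains $0$. It follows that

$$\inf_{g\in G_\delta}\sum_{j,l}|\langle\pi(g)\eta_j,\eta_l\rangle|^2=0.$$

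Hence there is a net $g_k\in G_\delta$ with $\pi(g_k)\to0$ weakly on $\mathcal H_\delta$. This net eventually leaves every finite set.

For $a,a',g\in G_\delta$, the number $\tau(u_a^*\theta(u_g)_{jl}u_{a'}^*u_g^*)$ is a matrix coefficient of $\pi(g)$ on $\mathcal H_\delta$, between vectors independent of $g$. Therefore

$$\widehat{\theta(u_{g_k})}(ag_ka')\to0\qquad(a,a'\in G_\delta).\tag{9}$$

Write $e_g=e_g^\delta\in V_\delta$. We claim that

$$\tau(\zeta^*\theta(u_{e_{g_k}})\xi u_{e_{g_k}})\to0\qquad\text{for all }\xi,\zeta\in\mathbb M_{n,1}(M).$$

This will contradict Lemma 5.1 for $\alpha=\delta$.

By (6), $\theta(u_{e_g})=\theta(u_g)\theta(u_{e_1})\theta(u_g)^*$. So the expression in the claim, at $g=g_k$, is a finite sum of terms

$$\tau(x_1\,w\,x_2\,w'^*\,x_3\,u_{e_g}).$$

Here $x_1,x_2,x_3\in M$ do not depend on $g$. The elements $w,w'$ are entries of $\theta(u_g)$, hence contractions supported in $G_\delta$. By bounded polynomial approximation and linearity, we may assume $x_j=u_{f_j}$ with $f_j\in G$.

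The modulus of the term is then at most $\sum|\hat w(h)|\,|\widehat{w'}(h')|$, where the sum is over the pairs $h,h'\in G_\delta$ with

$$hf_2h'^{-1}=f_1^{-1}e_gf_3^{-1}.\tag{10}$$

In (10), $h$ determines $h'$. Write

$$r_{\delta+1}(f_1^{-1})=b_1a_1,\qquad r_{\delta+1}(f_2)=b_2a_2,\qquad r_{\delta+1}(f_3^{-1})=b_3a_3,$$

with $b_j\in B_\delta$ and $a_j\in G_\delta$. Apply $r_{\delta+1}$ to (10) and compare the $B_\delta$-components:

$$h\cdot b_2=b_1\,e_{a_1g}\,(a_1\cdot b_3).$$

For all but finitely many $g$, the right side is nontrivial at the point $(a_1g,0)\in I_\delta$. For such $g$, the element $h^{-1}a_1g$ lies in the finite set $F=\{f\in G_\delta:(f,0)\in\operatorname{supp}b_2\}$. The term is therefore bounded in modulus by

$$\sum_{f\in F}|\hat w(a_1gf^{-1})|.$$

This tends to $0$ along $(g_k)$ by (9), which proves the claim. ∎

**Proposition 5.3.** *We have $\mu_0=\mu$. Moreover, there is $v\in\mathbb M_{n,1}(M)$ with $v^*v=1$ and $\theta(a)v=va$ for all $a\in M$.*

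*Proof.* Every finite-dimensional representation of $G_\delta$ is trivial. Indeed, its image is a perfect 2-group. By the Jordan–Schur theorem, a torsion subgroup of $GL_d(\mathbb C)$ has an abelian normal subgroup of finite index. The quotient is a finite perfect 2-group, hence trivial. So the image is abelian and perfect, hence trivial.

Apply this to $\operatorname{Ad}\pi$ on the operators of the subspace given by Lemma 5.2. It follows that $\pi(G_\delta)$ acts on that subspace by scalars.

If $\mu_0=\bar\mu$, the elements $a_0,b_0\in G_0$ of Lemma 3.1 satisfy $\pi(a_0)\pi(b_0)=-\pi(b_0)\pi(a_0)$. This is impossible for scalars. So $\mu_0=\mu$, and $\pi$ is an ordinary representation. Since $G_\delta$ is perfect, for each $\delta\in C$ there is a $\pi(G_\delta)$-fixed unit vector $\eta_\delta\in\mathcal H_\delta$.

By Lemma 3.4, one unit vector $\eta\in\mathcal H$ is within $1/2$ of $\eta_\delta$ for unboundedly many $\delta$. The projections of $\mathcal H$ onto the $\pi(G_\delta)$-fixed vectors decrease strongly to the projection onto the $\pi(G)$-fixed vectors. Each of them sends $\eta$ to a vector of norm at least $1/2$. Hence there is a $\pi(G)$-fixed unit vector $v\in\mathcal H$.

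It satisfies $\theta(a)v=va$ for all $a\in M$. So $v^*v\in L^1(M)$ commutes with $M$, and therefore equals $1$. In particular $v\in\mathbb M_{n,1}(M)$. ∎

### Proof of Theorem A(a)–(c)

Partition $\{\delta<\kappa:\operatorname{cf}\delta=\omega\}$ into stationary sets $R_{\gamma,0},R_{\gamma,1}$ ($\gamma<\kappa$). For $i\in\{0,1\}^\kappa$, construct $A_i\subset M_i$ from

$$S^{(i)}=\bigcup_{\gamma<\kappa}R_{\gamma,i(\gamma)}.$$

If $i\ne j$, then $S^{(i)}\setminus S^{(j)}$ is stationary.

**The factors.** Proposition 4.2(i) gives (c), and (b) for $i\ne j$. Proposition 5.3 gives (b) for $i=j$.

For (a), take $v_1$ as in Proposition 5.3. The projection $v_1v_1^*\le\theta(1)$ commutes with the range of $\theta$ and has unnormalised trace $1$. So $a\mapsto\theta(a)-v_1av_1^*$ is again a homomorphism. If it is nonzero, repeat the argument. After $k\le n$ steps we reach zero, and $v=(v_1,\dots,v_k)$ is as required.

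**The C\*-algebras.** By uniqueness of the trace, a nonzero homomorphism from $A_i$ or $A_i^{\rm op}$ into $\mathbb M_n(A_j)$ scales the trace. It therefore extends to a normal homomorphism of the weak closures. This gives (b) and (c).

Now let $A=A_i$, and let $\theta:A\to\mathbb M_n(A)$ be nonzero. We know that $\theta(a)=v(1_k\otimes a)v^*$ for an isometry $v\in\mathbb M_{n,k}(M)$. It remains to show that the entries of $v$ lie in $A$.

Choose $\alpha<\kappa$ such that $v$ is supported in $G_\alpha$. For $g\in G_\alpha$ and $j,j'\le n$, formula (7) gives

$$A\ni E_\alpha\big(\ell_\alpha u_g^*\,\theta(\ell_\alpha)_{jj'}\big)=\sum_{l=1}^kE_\alpha(\ell_\alpha u_g^*v_{jl}\ell_\alpha)\,v_{j'l}^*=\sum_{l=1}^k\widehat{v_{jl}}(g)\,v_{j'l}^*.$$

The columns of $v$ are linearly independent. So the vectors $(\widehat{v_{jl}}(g))_{l\le k}$ span $\mathbb C^k$ as $j$ and $g$ vary. Hence every $v_{j'l}$ lies in $A$. ∎

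## 6. Proof of Theorem A(d)

These arguments follow the pattern of [Su]. Let $A=A_i$, $M=M_i$ and $S=S^{(i)}$. Note that $\kappa\setminus S$ is stationary.

**Central sequences.** Every sequence in $M$ lies in some $L(G_\alpha)$. For $x\in L(G_\alpha)$, formula (7) gives $x-\tau(x)1=E_\alpha(x-\ell_\alpha x\ell_\alpha)$. Hence

$$\|x-\tau(x)1\|\le\|[x,\ell_\alpha]\|,$$

and the same holds for $\|\cdot\|_2$. So all central sequences of $A$ and of $M$ are trivial.

Call a unital von Neumann subalgebra $Q\subset M$ *small* if it lies in some $L(G_\alpha)$, and *large* otherwise.

**A small diffuse subalgebra is not regular.** Let $Q\subset L(G_\alpha)$ be diffuse. The elements $ge^\alpha_1h$ ($g,h\in G_\alpha$) are distinct. So $\ell^2(G_\alpha e^\alpha_1G_\alpha)$ is a copy of the coarse $L(G_\alpha)$-bimodule.

Let $u$ be a unitary normalising $Q$, and let $\eta$ be its projection onto this bimodule. Then $a\eta(u^*a^*u)=\eta$ for every unitary $a\in Q$. Letting $a$ tend weakly to $0$ gives $\eta=0$. So the normaliser of $Q$ is orthogonal to $\ell_\alpha$, and it does not generate $M$.

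**Large subalgebras.** Let $Q$ be large, with conditional expectation $E_Q$, and let $\delta<\kappa$. The elements $E_Q(u_g)$ with $g\in G_\delta$ generate a small subalgebra $Q_0\subsetneq Q$. For $x\in Q\setminus Q_0$, the element $w=x-E_{Q_0}x$ of $Q$ is nonzero and satisfies $E_\delta w=0$.

It follows that there are $c>0$, a stationary set $R$ of limit ordinals disjoint from $S$, and contractions $w_\delta\in Q$ such that

$$E_\delta w_\delta=0,\qquad\|w_\delta\|_2\ge c\qquad(\delta\in R).$$

Put $a_\delta=E_\delta(w_\delta^*w_\delta)$, so that $\|a_\delta\|_2\ge c^2$. By Lemma 3.4, we may assume $\|a_\gamma-a_\delta\|_2<c^4/2$ for all $\gamma,\delta\in R$.

Choose $\delta\in R$ which is a limit point of $R$ and satisfies $w_\gamma\in L(G_\delta)$ for all $\gamma\in R\cap\delta$. This is possible because both conditions hold on a club. For every $y\in M$ with $E_\delta y=0$, we then have

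$$\tau(w_\gamma^*\,y\,w_\gamma\,y^*)\to0\qquad(\gamma\nearrow\delta,\ \gamma\in R).\tag{11}$$

To see this, it suffices to treat polynomials $y$ supported outside $G_\delta$. By Lemma 3.3(ii), all the elements $E_\delta(yw_\gamma y^*)$ are supported in a single $G_\beta$ with $\beta<\delta$. So the trace in (11) vanishes for $\gamma\ge\beta$.

**Regular abelian subalgebras.** If the large algebra $Q$ were abelian, then for $\gamma\in R\cap\delta$,

$$\tau(w_\gamma^*w_\delta w_\gamma w_\delta^*)=\tau(w_\gamma^*w_\gamma a_\delta)\ge\tau(w_\gamma^*w_\gamma a_\gamma)-c^4/2=\|a_\gamma\|_2^2-c^4/2\ge c^4/2.$$

This contradicts (11) with $y=w_\delta$. So every abelian von Neumann subalgebra of $M$ is small, and no diffuse one is regular.

By [Su, Lemma 2.1 and Proposition 2.2], a regular abelian \*-subalgebra of $M$ or of $A$ generates a regular von Neumann subalgebra of $M$ that is either diffuse or finite-dimensional. It must therefore be finite-dimensional.

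**Tensor decompositions.** Suppose $M=Q\bar\otimes Q_1$ with both factors infinite-dimensional. Both are diffuse and regular, hence large. Take $w_\gamma\in Q$ and $\delta$ as above, and take $0\ne y\in Q_1$ with $E_\delta y=0$. Then

$$\tau(w_\gamma^*yw_\gamma y^*)=\|w_\gamma\|_2^2\|y\|_2^2\ge c^2\|y\|_2^2,$$

which contradicts (11).

Finally, suppose $A$ is a tensor product of two infinite-dimensional C\*-algebras. Its unique trace is then a product trace, so $M$ is a tensor product of two infinite-dimensional factors. We have just excluded this. ∎
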